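\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[hidelinks]{hyperref}

\newcommand{\cx}{\mathbb{C}}
\newcommand{\rl}{\mathbb{R}}
\newcommand{\itg}{\mathbb{Z}}
\newcommand{\ai}{\sqrt{-1}}
\newcommand{\del}{\partial}
\newcommand{\delbar}{\overline{\partial}}
\newcommand{\ve}{\varepsilon}
\newcommand{\per}{\mathrm{per}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\Area}{\mathrm{Area}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title{Ueda neighbourhoods of full measure in rational and K3 surfaces}
\author{Claude}
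\date{Autonomous unpublished manuscript}

\maketitle

{\bf Abstract.}
Let $S$ be the blow-up of the projective plane at nine points of a smooth cubic, and $Y$ the strict transform of the cubic. We prove that, if the normal bundle of $Y$ generates a dense subgroup of ${\rm Pic}^0(Y)$, then the line bundle $[Y]$ is unitary flat outside a compact set of measure zero. Under a weak arithmetic condition the complement of this set is a disc bundle over $Y$, so that Arnol'd's tubular neighbourhood fills almost all of $S$. We deduce a classification of the plurisubharmonic functions on $S\setminus Y$ and of the closed positive currents in $c_1(S)$. We also show that almost every K3 surface, and almost every projective one, is a flat slab in a quotient $\cx^2/\itg^3$ up to a set of measure zero.
\vskip3mm

\tableofcontents

\section{Introduction}

Solving the $\delbar$-equation on flat line bundles is the basic step in the study of neighbourhoods of compact curves with topologically trivial normal bundle.
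Let $S$ be the blow-up of $\mathbb{P}^2$ at nine points of a smooth cubic, possibly infinitely near along the cubic, and let $Y$ be the strict transform of the cubic. We call $(S,Y)$ a \emph{nine-point pair}. The curve $Y$ is anticanonical and its normal bundle $N$ has degree zero. We write $Y=\cx/L$ and $M:=S\setminus Y$, and denote by $\Omega$ the meromorphic $2$-form on $S$ with a simple pole along $Y$ and residue $dz$.
To bring a neighbourhood of $Y$ into normal form, one inverts $\delbar$ on $N^{-n}$ for every $n\geq 1$. Ueda's lemma \cite[Lemma 4]{Ueda}, in the $L^2$-form given by Hashimoto and Koike \cite{HK}, provides the estimate
\begin{equation}\label{eq:HK}
\|u\|_{L^2}\leq \frac{C}{\mathsf{d}(\mathbb{I}_Y,N^n)}\,\|\delbar u\|_{L^2}\qquad (u\in A^{0,0}(Y,N^{-n})),
\end{equation}
where $\mathsf{d}$ is a Euclidean distance on ${\rm Pic}^0(Y)$ and $\mathbb{I}_Y$ is the trivial bundle.

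Suppose that the divisors $\mathsf{d}(\mathbb{I}_Y,N^n)$ decay at most polynomially. Then $Y$ has a neighbourhood biholomorphic to a disc bundle in $N$ by Arnol'd's theorem \cite{Arnold}. In particular $[Y]$ is unitary flat near $Y$, which is the property studied by Ueda \cite{Ueda}, and $K_S^{-1}$ is semi-positive \cite{Brunella}. The arithmetic hypothesis was relaxed by Koike \cite{Koike} and Ogawa \cite{Ogawa}. Recently Chen, Filip, Sun, Tosatti and Zhang \cite{CFSTZ} proved that $[Y]$ is always unitary flat near $Y$, whereas Filip and Tosatti \cite{FT} found pairs with non-torsion $N$ which have no holomorphic tubular neighbourhood.

These theorems are local. They give a neighbourhood whose size is dictated by a proof of convergence, and they leave the rest of $S$ undescribed. The size matters, for example, in the gluing construction of K3 surfaces by Koike and Uehara \cite{KU}, where two such neighbourhoods have to overlap. To our knowledge it was not known whether the neighbourhood can be dense for a non-torsion $N$. In this paper we determine the largest neighbourhood for almost all $N$. Consider the following conditions.
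\begin{itemize}
\item[(A)] $N$ generates a dense subgroup of ${\rm Pic}^0(Y)$.
\item[(B)] $N$ is non-torsion and $\frac1n\log\mathsf{d}(\mathbb{I}_Y,N^n)\to 0$ as $n\to\infty$.
\end{itemize}
Condition (A) fails only on a countable union of circles in ${\rm Pic}^0(Y)$. Condition (B) follows from the Diophantine condition and from the Brjuno condition. Our first result involves no bound on small divisors.

\begin{theorem}\label{thm:main_1}
Let $(S,Y)$ be a nine-point pair satisfying {\rm (A)}. Then there exists a continuous plurisubharmonic exhaustion function $h\colon M\to[0,\infty)$ with the following properties.
\begin{enumerate}
\item The compact set $K:=\{h=0\}$ is non-empty and has Lebesgue measure zero.
\item On $M\setminus K$ the function $h$ is pluriharmonic and has no critical points. For each $s>0$, the level set $\{h=s\}$ is a Levi-flat $3$-torus with dense leaves.
\item The line bundle $[Y]$ is unitary flat on $U:=S\setminus K$. It has a flat metric there for which its canonical section has norm $e^{-h}$.
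\item For all $s>0$, it holds that $\int_{\{h<s\}}\Omega\wedge\overline{\Omega}=8\pi\Area(Y)\,s$.
\end{enumerate}
\end{theorem}

Near $Y$, the function $h$ is the one found in \cite{CFSTZ} up to an additive constant. The new point is that it continues, without singularities, until it has swept out the whole volume of $S$. The identity (4) then determines the constant, that is, the exact radius of the neighbourhood. Under (B) we obtain a global form of Arnol'd's theorem.

\begin{theorem}\label{thm:main_2}
Let $(S,Y)$ be a nine-point pair satisfying {\rm (A)} and {\rm (B)}. Then there is a biholomorphism from the unit disc bundle $\{|w|<1\}\subset N$ of a flat metric onto the open set $U\subset S$ of full measure. It is the identity on $Y$, and it pulls back $\Omega$ to $\frac{dw}{w}\wedge dz$ and $h$ to $-\log|w|$.
\end{theorem}

Condition (A) cannot be replaced here by the assumption that $N$ is non-torsion, even for Diophantine $N$ (Proposition \ref{prop:sharp}). Since $K$ is negligible, Theorem \ref{thm:main_1} also describes the global pluripotential theory of the anticanonical class. Put $T_s:=[Y]+dd^c\max(h,s)$ for $0\leq s<\infty$ and $T_\infty:=[Y]$, where $[Y]$ now denotes the current of integration.

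\begin{corollary}\label{cor:main}
Assume {\rm (A)}. The plurisubharmonic functions on $S\setminus Y$ are exactly the functions $F\circ h$ with $F\colon[0,\infty)\to\rl$ convex and non-decreasing. The map $m\mapsto\int T_s\,dm(s)$ is a bijection from the probability measures on $[0,\infty]$ onto the closed positive currents in $c_1(S)$.
\end{corollary}

We next turn to K3 surfaces. For a homomorphism $\per\colon\Lambda\to\cx$, where $\Lambda\cong\itg^3$, consider the following conditions.
\begin{itemize}
\item[(A$'$)] The image of $\per$ is dense in $\cx$.
\item[(B$'$)] For each $\ve>0$ there is $c>0$ such that $|\per(v)|\geq ce^{-\ve|v|}$ for all $v\in\Lambda\setminus\{0\}$.
\end{itemize}
By a \emph{slab} we mean an open set $\{0<t<b\}\subset\cx^2/\Gamma$, where $t$ is a real linear function on $\cx^2$ and $\Gamma\cong\itg^3$ is a lattice in the hyperplane $\{t=0\}$.

\begin{theorem}\label{thm:main_3}
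Let $X$ be a K3 surface and $\Omega_X$ a non-zero holomorphic $2$-form. Let $\Lambda\subset H_2(X,\itg)$ be a primitive isotropic sublattice of rank three with $\Lambda^\perp/\Lambda\cong E_8(-1)^{\oplus 2}$. Assume that the periods of $\Omega_X$ on $\Lambda$ satisfy {\rm (A$'$)} and {\rm (B$'$)}. Then $X$ has an open subset of full measure which is biholomorphic to a slab, and on which $\Omega_X$ has constant coefficients.

Such a sublattice exists for almost every K3 surface, and for almost every polarised K3 surface of any given degree.
\end{theorem}

Here ``almost every'' refers to the Lebesgue measure class on the period domain. Koike and Uehara \cite{KU} constructed K3 surfaces containing a slab, and Lequen \cite{Lequen} deduced that almost every K3 surface contains one. Theorem \ref{thm:main_3} says that one slab accounts for the whole volume, for instance on almost every quartic surface in $\mathbb{P}^3$. It may be compared with the description of a compact Riemann surface as the closure of a single flat cylinder of a Jenkins--Strebel differential.

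In order to prove these results we do not continue $h$ step by step. We change the curve at infinity instead. The open surface $(M,\Omega)$ has many compactifications by elliptic curves, and each of them is again a nine-point pair. Under (A) we can choose one for which the period lattice of the residue of $\Omega$ has bounded shape and is as small as we like. A version of the local theorem which is uniform in the pair then gives a neighbourhood of infinity whose complement has arbitrarily small volume.

Several ingredients come from earlier work. The fixed point argument in Proposition \ref{prop:normal} is that of \cite{CFSTZ}, and we include it because we need its uniformity. The compactification of a cylindrical end by means of holomorphic cylinders follows Haskins, Hein and Nordstr\"om \cite{HHN}. That $M$ should have other compactifications is suggested by the Riemann--Hilbert correspondence for elliptic difference equations, see \cite{Rains}. The principle that a homogeneous invariant must vanish when an arithmetic group makes the periods small is borrowed from the ergodic theory of hyperk\"ahler structures \cite{Verbitsky, SSV}. The gluing in \S\ref{section:K3} is that of \cite{KU}.

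\vskip3mm
{\bf Organisation of the paper. }
In \S\ref{section:models} and \S\ref{section:change} we study the complement of the zero section in a flat line bundle, and the different elliptic curves over which it fibres. Cylindrical ends are introduced in \S\ref{section:ends}, compactified in \S\ref{section:cpt}, and put into normal form in \S\ref{section:normal}. The main results are proved in \S\ref{section:proofs}. In \S\ref{section:examples} we apply them to Inoue surfaces and show that (A) cannot be dropped.

\vskip3mm
{\bf Notation. }
\begin{itemize}
\item $dd^c:=\frac{\ai}{\pi}\del\delbar$. Plurisubharmonic functions are not identically $-\infty$.
\item $\Vol(V):=\int_V\Omega\wedge\overline\Omega$ and $\Area(Y):=\int_Y\frac{\ai}{2}dz\wedge d\bar z$.
\item A $2$-form $\frac{dW}{W}\wedge dZ$ has residue $dZ$ along $\{W=0\}$.
\item $\mathcal{T}:=\{\tau\in\cx\mid 0\leq{\rm Re}\,\tau\leq1,\ 1\leq{\rm Im}\,\tau\leq2\}$.
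\item Standard facts on compact surfaces, including the Torelli theorem and the surjectivity of the period map for K3 surfaces, are used as in \cite{BHPV}.
\end{itemize}

\section{Preliminaries}\label{section:prelim}

\subsection{Flat line bundles and their periods}\label{section:models}

Let $L\subset\cx$ be a lattice and $\rho\colon L\to{\rm U}(1)$ a character. Let $N$ be the quotient of $\cx\times\cx$ by $(z,w)\sim(z+\lambda,\rho(\lambda)w)$. Every element of ${\rm Pic}^0(\cx/L)$ arises in this way from a unique $\rho$. Setting $w=e^y$, we identify the complement of the zero section with
\[
G=G(L,\rho):=\cx^2/\Gamma,\qquad \Gamma:=\{(\lambda,y)\mid\lambda\in L,\ e^y=\rho(\lambda)\}.
\]
We write $y=-t+\ai\theta$ and $\Omega_0:=dy\wedge dz$, and give $G$ the metric $|dz|^2+|dy|^2$. The group $\Gamma$ is a lattice in $\{t=0\}$, so that $G=T\times\rl$ for a flat $3$-torus $T$.

Each character $\chi$ of $T$ has the form $\exp(az-\bar a\bar z+\ai n\theta)$ with $a=a(\chi)\in\cx$ and $n=n(\chi)\in\itg$. The function $E_\chi:=\chi e^{-nt}$ on $G$ satisfies
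\begin{equation}\label{eq:symbols}
\del_zE_\chi=aE_\chi,\qquad \del_{\bar z}E_\chi=-\bar aE_\chi,\qquad \del_yE_\chi=nE_\chi,\qquad\del_{\bar y}E_\chi=0.
\end{equation}
If $a(\chi)=0$, then $\rho^{n(\chi)}=1$. Hence $a(\chi)\neq0$ for all $\chi\neq1$ when $N$ is non-torsion.

The functions $u$ on $T$ with $\del_\theta u=\ai nu$ are the sections of $N^{-n}$, and $\del_{\bar z}$ is the $\delbar$-operator of this bundle. We use the following case of the uniform H\"ormander estimate.

\begin{theorem}[{\cite[Theorem 1.1]{HK}}]\label{thm:HK}
For an elliptic curve $Y$ there is $C>0$ with the following property. For every $F\in{\rm Pic}^0(Y)\setminus\{\mathbb{I}_Y\}$ and every smooth $F$-valued $(0,1)$-form $v$, the equation $\delbar u=v$ has a unique smooth solution, and $\|u\|_{L^2}\leq C\,\mathsf{d}(\mathbb{I}_Y,F)^{-1}\|v\|_{L^2}$.
\end{theorem}

The periods of $\Omega_0$ form the homomorphism
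\[
\per\colon H_2(G,\itg)=\textstyle\bigwedge^2\Gamma\to\cx,\qquad\gamma\wedge\gamma'\mapsto\Omega_0(\gamma,\gamma').
\]
Take a basis $\lambda_1,\lambda_2$ of $L$ and write $\rho(\lambda_j)=e^{2\pi\ai p_j}$. Then $e:=(0,2\pi\ai)$ and $\gamma_j:=(\lambda_j,2\pi\ai p_j)$ form a basis of $\Gamma$, and
\begin{equation}\label{eq:periods}
\per(e\wedge\gamma_j)=2\pi\ai\lambda_j,\qquad\per(\gamma_1\wedge\gamma_2)=2\pi\ai\nu,\qquad\nu:=p_1\lambda_2-p_2\lambda_1.
\end{equation}

\begin{lemma}\label{lem:arith}
The bundle $N$ is non-torsion if and only if $\per$ is injective. It satisfies {\rm (A)}, respectively {\rm (B)}, if and only if $\per$ satisfies {\rm (A$'$)}, respectively {\rm (B$'$)}.
\end{lemma}

\begin{proof}
The map $\rho\mapsto\nu$ is an isomorphism of real tori ${\rm Pic}^0(Y)\to\cx/L$, and the image of $\per$ is $2\pi\ai(L+\itg\nu)$. This proves the first two equivalences. The distance $\mathsf{d}(\mathbb{I}_Y,N^n)$ is comparable to the minimum of $|\per(v)|$ over those $v$ whose coefficient of $\gamma_1\wedge\gamma_2$ is $n$. This minimum is attained at a vector with $|v|=O(|n|)$, which proves the last equivalence.
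\end{proof}

\subsection{Changing the elliptic curve}\label{section:change}

The complex Lie group $G$ does not determine the curve $\cx/L$.

\begin{lemma}\label{lem:change}
Let $t\neq0$ be a real linear function on $\cx^2$, $\Gamma$ a lattice in $\{t=0\}$, and $\Omega_0\neq0$ a constant holomorphic $2$-form. Let $v_1,v_2$ be part of a basis of $\bigwedge^2\Gamma$ such that
\[
L':=(2\pi\ai)^{-1}(\itg\,\per(v_1)+\itg\,\per(v_2))
\]
is a lattice in $\cx$. Then there are a character $\rho'$ of $L'$ and a complex linear isomorphism $\cx^2/\Gamma\to G(L',\rho')$ which preserves $\Omega_0$ and multiplies $t$ by a positive constant.
\end{lemma}

\begin{proof}
There is a primitive $e'\in\Gamma$, unique up to sign, with $e'\wedge\Gamma=\itg v_1+\itg v_2$. The complex linear function $z':=(2\pi\ai)^{-1}\Omega_0(e',\cdot)$ induces an isomorphism $\Gamma/\itg e'\to L'$.

Let $y$ be the complex linear function with ${\rm Re}\,y=-t$, so that $y(\Gamma)\subset\ai\rl$. If $y(e')=0$, then $z'$ is a multiple of $y$ and $L'$ lies in a real line, which is absurd. Thus $c:=2\pi\ai/y(e')$ is a real number, and we choose the sign of $e'$ so that $c>0$. Put $y':=cy$. The forms $\Omega_0$ and $dy'\wedge dz'$ have the same contraction with $e'$, so they are equal. In the coordinates $(z',y')$ we have $e'=(0,2\pi\ai)$ and $y'(\Gamma)\subset\ai\rl$. It remains to set $\rho'(z'(\gamma)):=e^{y'(\gamma)}$.
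\end{proof}

\begin{lemma}\label{lem:small}
Assume that $\per\colon\itg^3\to\cx$ has dense image, and let $\ve>0$. Then there is a part $v_1,v_2$ of a basis of $\itg^3$ such that $0<|\per(v_1)|<\ve$ and $\per(v_2)/\per(v_1)\in\mathcal{T}$.
\end{lemma}

\begin{proof}
By density there is $v_1$ with $0<|\per(v_1)|<\ve$, and after division by an integer it is primitive. The homomorphism $f:={\rm Im}(\per/\per(v_1))$ from $\itg^3/\itg v_1\cong\itg^2$ to $\rl$ has dense image. In the same way we find a primitive $u\in\itg^2$ with $0<|f(u)|<1$. Complete it to a basis $u,u'$. For a suitable integer $k$, the primitive vector $u'+ku$ satisfies $1\leq f(u'+ku)\leq2$. We lift it to $v_2\in\itg^3$ and add a multiple of $v_1$ to adjust the real part of the ratio.
\end{proof}

\subsection{Cylindrical ends}\label{section:ends}

Let $M$ be a connected complex surface with a nowhere vanishing holomorphic $2$-form $\Omega$.

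\begin{definition}
An \emph{end} of $M$ modelled on $G=G(L,\rho)$ is a smooth open embedding $\iota$ of $\{t>c\}\subset G$ into $M$ such that the function which equals $t\circ\iota^{-1}$ on the image, and $c$ elsewhere, is a continuous exhaustion function. The end is \emph{cylindrical} if, for some $0<\delta\leq1$ and some constants $A_k$,
\[
|\nabla^k(\iota^*\Omega-\Omega_0)|\leq A_ke^{-\delta t}\qquad(k\geq0).
\]
We call a quantity \emph{controlled} if it is bounded in terms of $c$, $\delta$, finitely many $A_k$, and a compact set of lattices containing $L$. The bound must not depend on $\rho$.
\end{definition}

We often identify an end with its image. The volume and the inverse of the injectivity radius of $T$ are controlled, and hence so are the constants in the Sobolev embeddings on $T$ and $G$.

\begin{remark}\label{rmk:periods}
On a cylindrical end, $\iota^*\Omega$ has the same periods as $\Omega_0$, as one sees by translating a cycle to infinity. Given two ends of $M$, each tail $\{t>s\}$ of one contains a tail of the other. The inclusions identify their second homology groups. Thus $\per$ is an invariant of $(M,\Omega)$. By Lemma \ref{lem:arith}, each of the conditions ``non-torsion'', (A) and (B) holds for the model of every cylindrical end as soon as it holds for one.
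\end{remark}

\begin{lemma}\label{lem:ninepoint}
Let $(S,Y)$ be a nine-point pair. Then $M=S\setminus Y$ is simply connected. It has a cylindrical end, with $c=0$ and $\delta=1$, which is modelled on the normal bundle $N$ and extends to a smooth tubular neighbourhood of $Y$. For the pairs with $L=\itg+\itg\tau$ and $\tau\in\mathcal{T}$, the ends can be chosen so that each $A_k$, and $\Vol(M\setminus\{t>s\})$ for each $s>0$, is bounded independently of the pair.
\end{lemma}

\begin{proof}
The fundamental group of the complement of a smooth cubic is cyclic, generated by a meridian, and it surjects onto $\pi_1(M)$. The meridian bounds a disc in the last exceptional curve. Hence $M$ is simply connected.

Choose a smooth tubular neighbourhood map from a disc bundle in $N$ to $S$ which is the identity on $Y$ and on the normal bundle. We scale the flat metric so that the map is defined near the closed unit disc bundle. Locally there are holomorphic coordinates $(Z,W)$ on $S$ with $Y=\{W=0\}$ which pull back to $Z=z+O(|w|)$ and $W=w+O(|w|^2)$, with smooth remainders. Then $Z-z$ and $W/w-1$ are $O(e^{-t})$, together with all their derivatives in the coordinates $(z,y)$. Since $\Omega=(1+O(W))\frac{dW}{W}\wedge dZ$, the end is cylindrical.

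Every pair with $L=\itg+\itg\tau$ is obtained from the Weierstrass cubic of $L$ by blowing up nine points $q_1,\dots,q_9\in\cx/L$ in turn on its strict transforms. This gives a proper holomorphic submersion over the space of parameters $(\tau,q_1,\dots,q_9)$, in which the curves $Y$ form a smooth divisor and $\Omega$ varies holomorphically. The choices above can be made smoothly in the parameters, at least locally. The set of parameters with $\tau\in\mathcal{T}$ is compact, and the last assertion follows.
\end{proof}

\subsection{Compactification of cylindrical ends}\label{section:cpt}

A form on $G$ is \emph{horizontal} if it involves only $dz$ and $d\bar z$. We put $d_H:=dz\wedge\del_z+d\bar z\wedge\del_{\bar z}$. The first step is to make the cylinders $\{z={\rm const}\}$ holomorphic; compare \cite{HHN, CFSTZ}. It is important that $\delta$ may be small.

\begin{lemma}\label{lem:straight}
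Let $\iota$ be a cylindrical end. There are a controlled $R$ and a smooth map $\phi\colon\{t\geq R\}\to\cx^2$, with $\|\phi\|_{C^3}\leq\frac12$ and with all derivatives $O(e^{-\delta t/2})$, such that $\iota_1:=\iota\circ(\id+\phi)$ is a cylindrical end on $\{t>R\}$ and
\begin{equation}\label{eq:straight}
\iota_1^*\Omega=dy\wedge\alpha+\beta.
\end{equation}
Here $\alpha$ and $\beta$ are horizontal. The coefficients of $\alpha-dz$ and of $\beta$ are holomorphic in $w=e^y$, and they extend smoothly by zero across $\{w=0\}$.
\end{lemma}

\begin{proof}
The bundle of $(0,1)$-vectors of $M$ is the kernel of $\Omega$. For large $t$ it is the graph of a $2\times2$ matrix $\mu$, which maps the span of $\del_{\bar z},\del_{\bar y}$ to the span of $\del_z,\del_y$ and satisfies $|\nabla^k\mu|\leq C_ke^{-\delta t}$. Put $\mathbf{e}:={}^t(0,1)$. The map $\id+\phi$ sends $\del_{\bar y}$ into this graph if and only if
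\begin{equation}\label{eq:CR}
\del_{\bar y}\phi=\mu(\id+\phi)\cdot\bigl(\mathbf{e}+\overline{\del_y\phi}\bigr).
\end{equation}

We solve (\ref{eq:CR}) in the weighted Sobolev space $\mathcal{H}:=e^{-\delta t/2}H^6(G,\cx^2)$. On the function $\chi\,e^{(\ai\xi-\delta/2)t}$, where $\xi\in\rl$, the operators $2\del_{\bar y}$ and $2\del_y$ act as multiplication by
\[
\tfrac{\delta}{2}-n(\chi)-\ai\xi\qquad\text{and}\qquad\tfrac{\delta}{2}+n(\chi)-\ai\xi.
\]
As $n(\chi)$ is an integer and $0<\delta/2\leq1/2$, the first multiplier is bounded away from zero, and the ratio of the second to the first is bounded. Hence $\del_{\bar y}$ has a translation invariant inverse $P$ such that $P$ and $\del_yP$ are bounded on $\mathcal{H}$ in terms of $\delta$.

Let $\eta(t)$ be the translate of a fixed cut-off function which is $0$ for $t\leq R-1$ and $1$ for $t\geq R$. Put
\[
\mathcal{F}(\psi):=\eta\cdot\mu(\id+P\psi)\cdot\bigl(\mathbf{e}+\overline{\del_yP\psi}\bigr).
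\]
The space $H^6(G)$ is an algebra and embeds in $C^3$, and $\mu$ is smooth with the bounds above. Therefore, for large $R$, the map $\mathcal{F}$ is smooth on the unit ball of $\mathcal{H}$, and on this ball it has norm at most $Ce^{-\delta R/2}$ and Lipschitz constant at most $Ce^{-\delta R}$, with $C$ controlled. For a controlled $R$ it has a unique fixed point $\psi$ there. Then $\phi:=P\psi$ solves (\ref{eq:CR}) on $\{t\geq R\}$, and its $C^3$-norm on this set is at most $\frac12$.

If we translate $\eta$ and $\mu$ by a small element of $G$, then $\mathcal{F}$, and hence its fixed point, depends smoothly on the translation. By uniqueness the new fixed point is the translate of $\psi$. Thus all derivatives of $\psi$ lie in $\mathcal{H}$, and all derivatives of $\phi$ are $O(e^{-\delta t/2})$. Since $|\phi|,|d\phi|\leq\frac12$, the map $\id+\phi$ is an embedding whose image contains $\{t>R+1\}$. So $\iota_1$ is a cylindrical end.

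By (\ref{eq:CR}) the contraction of $\iota_1^*\Omega$ with $\del_{\bar y}$ vanishes, which gives (\ref{eq:straight}). As $\Omega$ is closed, Cartan's formula shows that the coefficients are annihilated by $\del_{\bar y}$. Those of $\alpha-dz$ and $\beta$ tend to zero as $t\to\infty$. They extend smoothly across $\{w=0\}$ by the Cauchy integral formula in $w$.
\end{proof}

\begin{proposition}\label{prop:cpt}
Assume that $M$ is simply connected and has a cylindrical end modelled on $G(L',\rho')$. Then there is a nine-point pair $(S',Y')$ with $S'\setminus Y'\cong M$ and $Y'=\cx/L'$, such that $\Omega$ has a simple pole along $Y'$ with residue $dz$.
\end{proposition}

\begin{proof}
Attach the zero section $Y'=\{w=0\}$ to $M$ by means of $\iota_1$. We obtain a compact smooth manifold $S'$. In a local flat frame, the form
\[
w\,\iota_1^*\Omega=dw\wedge\alpha+w\beta
\]
is smooth up to $Y'$, has square zero, and equals $dw\wedge dz$ at the points of $Y'$. Its kernel defines a smooth almost complex structure which extends the complex structure of $M$. This structure is integrable by continuity, and $Y'$ is a complex curve isomorphic to $\cx/L'$, with $(Y')^2=0$.

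The discs $\{z={\rm const}\}$ are holomorphic, with holomorphic coordinate $w$. Hence a local holomorphic defining function $W$ of $Y'$ is the product of $w$ and a smooth nowhere vanishing function. So $W\Omega$ extends to a nowhere vanishing holomorphic form, which equals $dW\wedge dz$ along $Y'$. Thus $\Omega$ has a simple pole with residue $dz$, and $K_{S'}=[-Y']$.

The surface $S'$ is simply connected, because $M$ is, and all its plurigenera vanish. It is therefore projective, and rational by Castelnuovo's criterion. By adjunction its curves have self-intersection at least $-2$, and each $(-1)$-curve meets $Y'$ transversally at one point. Contracting $(-1)$-curves, we arrive at $\mathbb{P}^2$, $\mathbb{F}_0$ or $\mathbb{F}_2$ with a smooth anticanonical curve, and all the centres lie on this curve. There is at least one centre, since $K_{S'}^2=0$. The negative section of $\mathbb{F}_2$ is disjoint from the anticanonical curve, so the blow-up of $\mathbb{F}_0$ or $\mathbb{F}_2$ at the first centre dominates $\mathbb{P}^2$. Hence $S'$ is a blow-up of $\mathbb{P}^2$ at points of a smooth cubic, and there are nine of them because $K_{S'}^2=0$.
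\end{proof}

\subsection{Normal ends}\label{section:normal}

\begin{definition}
A cylindrical end $\iota$ is \emph{normal} if $\iota^*\Omega=dy\wedge\alpha$, where
\begin{equation}\label{eq:normal}
\alpha=dz+\sum_{n(\chi)\geq1}(\alpha_{1,\chi}\,dz+\alpha_{2,\chi}\,d\bar z)E_\chi,\qquad d_H\alpha=0,
\end{equation}
with constants $\alpha_{1,\chi},\alpha_{2,\chi}$.
\end{definition}

The following is the theorem of \cite{CFSTZ}, with attention paid to the constants.

\begin{proposition}\label{prop:normal}
Let $\iota$ be a cylindrical end. There are a controlled $R'$ and a normal end $\iota\circ\Phi$ on $\{t>R'\}$, where $\Phi-\id$ is bounded by $2$ and tends to zero as $t\to\infty$.
\end{proposition}

\begin{proof}
We start from (\ref{eq:straight}) and put $R_1:=R+1$. The coefficients of $\alpha-dz$ and $\beta$ are series in the $E_\chi$ with $n(\chi)\geq1$. Let $\gamma=\gamma_1\,dz+\gamma_2\,d\bar z$ be the series of the same type with $\del_y\gamma=\alpha-dz$. Closedness of (\ref{eq:straight}) gives $\del_y\beta=d_H\alpha$. Hence $\beta=d_H\gamma$ and
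\[
\iota_1^*\Omega=\Omega_0+d\gamma.
\]

For $s\in\rl$, let $\mathcal{B}_s$ be the Banach algebra of series $f=\sum_{n(\chi)\geq1}f_\chi E_\chi$ with finite norm $\|f\|_s:=\sum|f_\chi|e^{-n(\chi)s}$. The $C^2$-norm of $\alpha$ on $\{t=R_1\}$ is controlled, and the $H^2$-norm on a $3$-torus bounds the sum of the absolute values of the Fourier coefficients. So $\|\gamma_j\|_{R_1}$ is controlled. Define an operator $B$ by $BE_\chi:=-(a(\chi)/\overline{a(\chi)})E_\chi$ if $a(\chi)\neq0$, and $BE_\chi:=0$ otherwise. It has norm at most one on $\mathcal{B}_s$, whatever $\rho$ may be, and $\del_{\bar z}B=\del_z$ by (\ref{eq:symbols}).

For $f\in\mathcal{B}_s$ put $\Phi_f(z,y):=(z,y+f)$. We have $E_\chi\circ\Phi_f=E_\chi e^{n(\chi)f}$. Therefore, on the unit ball of $\mathcal{B}_s$, both the norm and the Lipschitz constant of the map $f\mapsto\gamma_j\circ\Phi_f$ are at most
\[
\|\gamma_j\|_{R_1}\cdot\sup_{n\geq1}\,ne^{-n(s-1-R_1)}.
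\]
For a controlled $s$ this is less than $\frac14$, and the contraction principle gives a solution of
\begin{equation}\label{eq:fixed}
f=-\gamma_1\circ\Phi_f+B(\gamma_2\circ\Phi_f),\qquad\|f\|_s\leq\tfrac12.
\end{equation}
The translation argument in the proof of Lemma \ref{lem:straight}, applied to the translations of $T$, shows that $f$ is smooth. On $\{t\geq s+1\}$ we have $|f|,|\del_yf|\leq\frac12$, so that $\Phi_f$ is an embedding there.

Put $\sigma:=f\,dz+\Phi_f^*\gamma=\sigma_1\,dz+\sigma_2\,d\bar z$. Then
\[
\Phi_f^*\iota_1^*\Omega=\Omega_0+d\sigma=dy\wedge(dz+\del_y\sigma)+d_H\sigma.
\]
Equation (\ref{eq:fixed}) says that $\sigma_1=B\sigma_2$. Hence $\del_{\bar z}\sigma_1=\del_z\sigma_2$, that is, $d_H\sigma=0$. The proposition follows with $R':=s+1$ and $\Phi:=(\id+\phi)\circ\Phi_f$.
\end{proof}

\begin{lemma}\label{lem:properties}
Let $V=\{t>c\}$ be a normal end modelled on $G(L,\rho)$, and assume that the corresponding bundle $N$ is non-torsion.
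\begin{enumerate}
\item The function $t$ is pluriharmonic on $V$, and its level sets are Levi-flat with dense leaves. Every plurisubharmonic function on $\{t>s\}$, where $s\geq c$, is a convex function of $t$.
\item $\Vol(\{s<t<s'\})=8\pi\Area(\cx/L)(s'-s)$ for $c\leq s<s'$.
\item If $N$ satisfies {\rm (B)}, there is a function $g$ on $V$, tending to zero as $t\to\infty$, such that $\Psi:=(z+g,y)$ is a biholomorphism from $V\subset M$ onto $\{t>c\}\subset G$ with $\Psi^*\Omega_0=\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Since $dy\wedge\Omega=0$, the closed form $dy$ is of type $(1,0)$ on $M$. So $y$ is locally a holomorphic function and $t=-{\rm Re}\,y$ is pluriharmonic. The leaves are the images of the planes $\{y={\rm const}\}$. They are dense in the level sets because $a(\chi)\neq0$ for $\chi\neq1$.

A plurisubharmonic function attains its maximum on each level set. It equals this maximum on a whole leaf by the maximum principle, and then on the whole level set by upper semi-continuity. Finally, a plurisubharmonic function which depends only on ${\rm Re}\,y$ is convex.

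(2) Write $\alpha=\alpha_1\,dz+\alpha_2\,d\bar z$. Then
\[
\Omega\wedge\overline\Omega=(|\alpha_1|^2-|\alpha_2|^2)\,(\ai\,dy\wedge d\bar y)\wedge(\ai\,dz\wedge d\bar z).
\]
The equation $d_H\alpha=0$ reads
\begin{equation}\label{eq:closed}
-\overline{a(\chi)}\,\alpha_{1,\chi}=a(\chi)\,\alpha_{2,\chi}.
\end{equation}
Hence $|\alpha_{1,\chi}|=|\alpha_{2,\chi}|$. By Parseval's identity the mean value of $|\alpha_1|^2-|\alpha_2|^2$ on each level set is $1$, which gives (2).

(3) Put $g:=-\sum\overline{a(\chi)}^{\,-1}\alpha_{2,\chi}E_\chi$. Formally $d_Hg=\alpha-dz$ by (\ref{eq:closed}). Write $g=\sum g_ne^{-nt}$ and $\alpha_2=\sum\alpha_{2,n}e^{-nt}$, where $g_n$ and $\alpha_{2,n}$ are sections of $N^{-n}$. Then $\del_{\bar z}g_n=\alpha_{2,n}$. Theorem \ref{thm:HK}, applied to $g_n$ and to its derivatives along $T$, gives
\[
\|g_n\|_{H^k(T)}\leq C\,\mathsf{d}(\mathbb{I}_Y,N^n)^{-1}\|\alpha_{2,n}\|_{H^k(T)}\leq C_{k,s}\,\mathsf{d}(\mathbb{I}_Y,N^n)^{-1}e^{ns}
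\]
for all $k$ and all $s>c$. By (B), the series $g$ converges with all derivatives on the whole of $\{t>c\}$.

Now $\Psi^*\Omega_0=dy\wedge(dz+d_Hg)=\Omega$, so $\Psi$ is a local biholomorphism. It maps each torus $\{t=s\}$ to itself by a covering map homotopic to the identity. Hence it is bijective.
\end{proof}

\section{Proof of the main results}\label{section:proofs}

\subsection{Outline of proof}

Let $(S,Y)$ be a nine-point pair satisfying (A). We first construct normal ends of $M$ whose complements have arbitrarily small volume. They come from different compactifications, and so have different models. In \S\ref{section:proof1} we show that they are nevertheless nested and carry one and the same pluriharmonic function. Their union will be $U\setminus Y$.

\begin{proposition}\label{prop:key}
For every $\ve>0$, the surface $M$ has a normal end $V$ with $\Vol(M\setminus V)<\ve$.
\end{proposition}

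\begin{proof}
Consider first any nine-point pair $(S',Y')$, with a $2$-form $\Omega'$ whose residue has period lattice $\itg+\itg\tau$ for some $\tau\in\mathcal{T}$. Apply Proposition \ref{prop:normal} to the end given by Lemma \ref{lem:ninepoint}. The resulting normal end contains the part $\{t>R'+2\}$ of the original end, and $R'$ is bounded independently of the pair. By the same lemma, the complement of the normal end has volume at most an absolute constant $C_0$.

Replacing $\Omega'$ by $\ell\Omega'$ and $z$ by $\ell z$, we obtain the following statement. If the period lattice of the residue is $\ell(\itg+\itg\tau)$ with $\ell\in\cx^*$ and $\tau\in\mathcal{T}$, then $S'\setminus Y'$ has a normal end whose complement has volume at most $C_0|\ell|^2$.

We return to $(S,Y)$. By Lemma \ref{lem:ninepoint}, $M$ is simply connected and has a cylindrical end modelled on $G(L,\rho)$. Its periods are dense by Lemma \ref{lem:arith}. Lemmas \ref{lem:small} and \ref{lem:change} identify $G(L,\rho)$ with $G(L',\rho')$, where
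\[
L'=\ell(\itg+\itg\tau),\qquad\tau\in\mathcal{T},\qquad C_0|\ell|^2<\ve.
\]
The identification is linear, preserves $\Omega_0$ and rescales $t$. So our end is also a cylindrical end modelled on $G(L',\rho')$, for some other value of $\delta$. By Proposition \ref{prop:cpt}, $M\cong S'\setminus Y'$ for a nine-point pair $(S',Y')$ on which the residue of the same form $\Omega$ has period lattice $L'$. The statement above, applied to $(S',Y')$, gives the required end.
\end{proof}

Note that the constants of the end modelled on $G(L',\rho')$ deteriorate as $\ve\to0$. This end is used only to produce $S'$. The uniform bound comes afterwards, from the compactness of the family of nine-point pairs.

\subsection{Proof of Theorem \ref{thm:main_1}}\label{section:proof1}

Let $V_0$ be the normal end obtained from $(S,Y)$ itself by Lemma \ref{lem:ninepoint} and Proposition \ref{prop:normal}. For $j\geq1$, let $V_j$ be a normal end with $\Vol(M\setminus V_j)<1/j$. Denote by $t_j$ the function $t$ on $V_j$. By Remark \ref{rmk:periods}, Lemma \ref{lem:properties} applies to every $V_j$.

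The function $t_j$ is defined on $\{t_0>s\}$ for large $s$. By Lemma \ref{lem:properties} (1), applied to $\pm t_j$, it is an affine function of $t_0$ there. Its slope is positive, since both functions tend to infinity. After an increasing affine change of $t_j$ we thus have proper pluriharmonic submersions
\[
h_j\colon V_j\to(c_j,\infty)\qquad(j\geq0)
\]
such that $h_0=t_0$ and each $h_j$ agrees with $h_0$ outside a compact subset of $M$.

We claim that, if $c_j\leq c_k$, then $V_k=\{h_j>c_k\}$ and $h_j=h_k$ on $V_k$. Consider the set of $s\geq c_k$ such that $\{h_j>s\}=\{h_k>s\}$ and $h_j=h_k$ on this set. It contains all large $s$, and it contains its infimum $s_0$. Suppose that $s_0>c_k$. Taking closures in $M$, we get $\{h_j\geq s_0\}=\{h_k\geq s_0\}$. By the identity theorem, $h_j=h_k$ on a neighbourhood of this set. For $s$ slightly smaller than $s_0$, both $\{h_j>s\}$ and $\{h_k>s\}$ lie in this neighbourhood, because the level sets are compact. This contradicts the choice of $s_0$ and proves the claim.

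The $h_j$ therefore patch to a pluriharmonic submersion
\[
h\colon V:=\textstyle\bigcup_jV_j\to(c_\infty,\infty),\qquad c_\infty:=\inf_jc_j.
\]
By Lemma \ref{lem:properties} (2), the volume of $\{s<h<s'\}$ is proportional to $s'-s$ within each $V_j$. The constant of proportionality is $8\pi\Area(Y)$, as we see by taking $s$ large. Since the compact set $M\setminus\{h>s'\}$ has finite volume, $c_\infty$ is finite. We subtract it from $h$, so that $c_\infty=0$.

Put $K:=M\setminus V$. It is the intersection of a nested family of non-empty compact sets, and $\Vol(K)\leq1/j$ for all $j\geq1$. Hence $K$ is non-empty and has measure zero. Extend $h$ by zero on $K$. For $s>0$, the function $\max(h,s)$ is a continuous exhaustion function of $M$. It is plurisubharmonic, because it is constant on $\{h<s\}$ and is the maximum of two pluriharmonic functions on $V$. Letting $s\to0$, we see that $h$ has the same properties. This proves (1), (2) and (4).

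Let $W$ be a local holomorphic defining function of $Y$. By the construction of $V_0$, the pluriharmonic function $h+\log|W|$ is bounded near $Y$, and so it extends to a pluriharmonic function across $Y$. Thus the metric on $[Y]|_U$ for which the canonical section has norm $e^{-h}$ is smooth and flat. This proves (3). \qed

\subsection{Proof of Theorem \ref{thm:main_2}}

Let $G_j=\cx^2/\Gamma_j$ be the model of $V_j$. By Remark \ref{rmk:periods}, each $G_j$ satisfies (B). Lemma \ref{lem:properties} (3) gives biholomorphisms $\Psi_j$ from $V_j$ onto a tail $\{t>c\}$ of $G_j$.

Holomorphic functions on a tail of $G_j$ are constant. Indeed, they are constant on the level sets of $t$ by Lemma \ref{lem:properties} (1), and these are real hypersurfaces. The map $\Psi_0\circ\Psi_j^{-1}$ is defined on such a tail, so its Jacobian matrix in the linear coordinates is constant. It is therefore the restriction of an affine map $A_j\colon G_j\to G_0$. It induces an isomorphism between the fundamental groups of the tails, so its linear part maps $\Gamma_j$ onto $\Gamma_0$, and $A_j$ is an isomorphism.

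The open embeddings $A_j\circ\Psi_j\colon V_j\to G_0$ agree near infinity, and the $V_j$ are connected and nested. Hence they patch to an open embedding $\Psi\colon U\setminus Y\to G_0$. By analytic continuation $\Psi^*\Omega_0=\Omega$, and $t\circ\Psi-h$ is constant. After scaling the flat metric of $N$, the image of $\Psi$ is $\{0<|w|<1\}$ and $h=-\log|w|$.

The corrections $\Phi-\id$ and $g$ used to define $\Psi_0$ tend to zero as $t\to\infty$. So $\Psi^{-1}$ extends continuously to the zero section, as the identity of $Y$. By the Riemann extension theorem it is a holomorphic bijection from $\{|w|<1\}$ onto $U$, and hence a biholomorphism. \qed

\subsection{Proof of Corollary \ref{cor:main}}

Let $\varphi$ be plurisubharmonic on $M$. By Lemma \ref{lem:properties} (1), $\varphi=F\circ h$ on $M\setminus K$ for a convex function $F$ on $(0,\infty)$. The maximum principle on the compact sets $\{h\leq s\}$ shows that $F$ is non-decreasing. Hence $F$ extends continuously to $0$, and $F\circ h$ is plurisubharmonic on $M$. Since $K$ has measure zero, the two plurisubharmonic functions $\varphi$ and $F\circ h$ agree almost everywhere, and so they are equal. Conversely, every such $F\circ h$ is plurisubharmonic.

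The closed positive currents in $c_1(S)$ are the currents $[Y]+dd^c\varphi$, where $\varphi$ is plurisubharmonic on $M$ and $\varphi\leq h+O(1)$. The function $\varphi$ is unique up to a constant. Thus $\varphi=F\circ h$ with $0\leq F'\leq1$. Such a function can be written as
\[
F(x)=F(0)+\int_{[0,\infty)}(\max(x,s)-s)\,dm(s)
\]
for a unique positive measure $m$ of mass at most one. We give the remaining mass to the point $\infty$, and obtain $[Y]+dd^c\varphi=\int T_s\,dm(s)$. \qed

\begin{remark}
The support of $T_0$ is exactly $K$. Indeed, if $h$ were pluriharmonic near a point of $K$, it would vanish identically there by the minimum principle. Since $T_0$ has continuous potentials, $K$ is not pluripolar. In particular it is not a curve.
\end{remark}

\subsection{Proof of Theorem \ref{thm:main_3}}\label{section:K3}

Choose a splitting $\Lambda^\perp=\Lambda\oplus E_+\oplus E_-$ with $E_\pm\cong E_8(-1)$. Take a basis of $\Lambda$ whose first two periods are linearly independent over $\rl$. By (\ref{eq:periods}), we can then find $G=G(L,\rho)$ and an identification $\Lambda=\bigwedge^2\Gamma$ under which the periods of $\Omega_X$ are those of $\Omega_0$. By Lemma \ref{lem:arith}, the corresponding bundle $N$ on $Y=\cx/L$ satisfies (A) and (B).

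\emph{Step 1. The two halves.}
Let $S$ be the blow-up of the Weierstrass cubic $Y$ at $q_1,\dots,q_9$. Denote by $H$ the class of a line and by $e_1,\dots,e_9$ the exceptional classes. The classes $e_k-e_{k+1}$ $(1\leq k\leq7)$ and $H-e_1-e_2-e_3$ span a lattice $E_8(-1)$, and $Y^\perp=\itg Y\oplus E_8(-1)$ in $H_2(S,\itg)$. The Gysin sequence
\[
0\to H_1(Y,\itg)\to H_2(M,\itg)\to Y^\perp\to0
\]
shows that $H_2(M,\itg)\cong H_2(T,\itg)\oplus E_8(-1)$, where the first summand is the radical of the intersection form.

Write a class in $Y^\perp$ as the difference of two smooth curves transverse to $Y$. Remove small discs around their points on $Y$, and join the boundaries by tubes over paths in $Y$. This gives a lift of the class to $M$. The form $\Omega$ vanishes on the curves, so the period of the lift is, up to sign and modulo $2\pi\ai L$, equal to $2\pi\ai$ times the restriction of the class to ${\rm Pic}^0(Y)=\cx/L$.

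The restrictions of the eight classes above and of $Y$ are $q_k-q_{k+1}$, $-(q_1+q_2+q_3)$ and $-\sum q_k$. These nine linear forms are independent, so their values can be prescribed arbitrarily. We may also change the lifts by elements of $H_1(Y,\itg)$. We thus find two nine-point pairs $(S_\pm,Y)$ with normal bundle $N$, and isometries
\[
H_2(M_\pm,\itg)\cong\Lambda\oplus E_\pm
\]
which preserve the periods. By Theorem \ref{thm:main_2}, $M_\pm$ is the union of $\{t>0\}\subset G$, on which $\Omega=\Omega_0$ and $h_\pm=t$, and of a compact null set $K_\pm$.

\emph{Step 2. Gluing.}
Let $\xi\in\cx^2$ satisfy $t(\xi)>0$. Glue the open sets $\{h_\pm<t(\xi)\}\subset M_\pm$ along the slab $\{0<t<t(\xi)\}$ by the involution $x\mapsto\xi-x$, which preserves $\Omega_0$. The result is a compact complex surface
\[
X_\xi=K_+\sqcup\{0<t<t(\xi)\}\sqcup K_-
\]
with a nowhere vanishing holomorphic $2$-form $\Omega_\xi$. It is simply connected by van Kampen's theorem, so it is a K3 surface. As $K_\pm$ have measure zero,
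\begin{equation}\label{eq:volume}
\int_{X_\xi}\Omega_\xi\wedge\overline{\Omega_\xi}=8\pi\Area(Y)\,t(\xi).
\end{equation}

The parameter $\xi$ ranges over a half-space, so we may identify the lattices $H_2(X_\xi,\itg)$ with each other. The Mayer--Vietoris sequence gives
\[
0\to\Lambda\oplus E_+\oplus E_-\to H_2(X_\xi,\itg)\to H_1(T,\itg)=\Gamma\to0.
\]
The orthogonal complement of $E_+\oplus E_-$, in $H_2(X_\xi,\itg)$ as in $H_2(X,\itg)$, is even and unimodular of rank six, and contains $\Lambda$ as a primitive isotropic sublattice. A basis of $\Lambda$ can be completed to a hyperbolic basis in both. Hence the identity of $\Lambda\oplus E_+\oplus E_-$ extends to an isometry $H_2(X_\xi,\itg)\cong H_2(X,\itg)$. Using it and Poincar\'e duality, we regard the class of $\Omega_\xi$ as a vector $\Pi(\xi)\in H_2(X,\cx)$.

\emph{Step 3. The periods.}
A class with image $\gamma\in\Gamma$ is represented by a chain near $K_+$, a chain near $K_-$, and a cylinder in the slab joining two translates of the loop $\gamma$. Moving $\xi$ changes only the cylinder. So the period of this class is an affine function of $\xi$ with linear part $\pm\Omega_0(\gamma,\xi)$. Thus $\Pi$ extends to an affine map on $\cx^2$, which is injective because $\Gamma$ spans $\cx^2$. The polynomial identities
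\[
\Pi(\xi)^2=0,\qquad\Pi(\xi)\cdot\overline{\Pi(\xi)}=8\pi\Area(Y)\,t(\xi)
\]
hold on a half-space by (\ref{eq:volume}), and hence for all $\xi\in\cx^2$.

By Step 1, $\Pi(\xi)$ and $[\Omega_X]$ have the same periods on $\Lambda^\perp$, so their difference lies in $\Lambda\otimes\cx$. Both have square zero, so the difference is orthogonal to $[\Omega_X]$. Thus $\Pi$ maps $\cx^2$ injectively into the affine plane
\[
[\Omega_X]+\bigl((\Lambda\otimes\cx)\cap[\Omega_X]^\perp\bigr),
\]
and therefore onto it. Take $\xi$ with $\Pi(\xi)=[\Omega_X]$. Since $[\Omega_X]\cdot\overline{[\Omega_X]}>0$, the second identity above gives $t(\xi)>0$. So $X_\xi$ exists, and $X\cong X_\xi$ by the Torelli theorem. This proves the first assertion.

\emph{Step 4. Almost all periods.}
The K3 lattice is the sum of $E_8(-1)^{\oplus2}$ and three hyperbolic planes. Let $\Lambda$ be spanned by one primitive isotropic vector from each plane. The period domain is open in a smooth quadric in the projectivisation of a space $Q$. Here $Q$ is the complexified lattice or, in the polarised case, the orthogonal complement of the polarisation. The three periods on $\Lambda$ are linearly independent on $Q$, because the polarisation is not isotropic. The rational map from the quadric to $\mathbb{P}^2$ which they define is dominant, because a quadratic form of rank at least $21$ cannot divide a non-zero polynomial in three linear forms. So the preimage of a null set is a null set. Condition (A$'$) holds almost everywhere on $\mathbb{P}^2$, and so does (B$'$) by the Borel--Cantelli lemma. \qed

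\section{Examples}\label{section:examples}

\subsection{Inoue surfaces}

Let $A\in{\rm SL}(3,\itg)$ have one real eigenvalue greater than $1$ and two non-real eigenvalues. Let $(a_1,a_2,a_3)$ be a real eigenvector and $(b_1,b_2,b_3)$ an eigenvector for a non-real eigenvalue, both with algebraic entries. The Inoue surface attached to $A$ \cite{Inoue} has an infinite cyclic covering $(\mathbb{H}\times\cx)/\Gamma$, where $\mathbb{H}$ is the upper half-plane and $\Gamma$ is generated by the three vectors $(a_k,b_k)$.

The periods are the numbers $a_jb_k-a_kb_j$. The kernel of the real linear extension of $\per$ is the line spanned by $(a_1,a_2,a_3)$. It lies in no rational plane, since the characteristic polynomial of $A$ is irreducible. Hence (A$'$) holds. The periods are algebraic, so (B$'$) follows from Liouville's inequality. By Lemma \ref{lem:change}, the covering is a tail of some $G(L,\rho)$, and every flat line bundle on $\cx/L$ is the normal bundle of a nine-point pair. Theorem \ref{thm:main_2} thus gives the following.

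\begin{corollary}
The infinite cyclic covering $(\mathbb{H}\times\cx)/\Gamma$ of the Inoue surface attached to $A$ is biholomorphic to an open subset of full measure in a smooth rational projective surface.
\end{corollary}

\subsection{Counterexamples to naive generalisations}

If $N$ is torsion, then $S$ has an elliptic fibration over $\mathbb{P}^1$ with $Y$ as a possibly multiple fibre. Every measure on $\mathbb{P}^1$ of the appropriate mass gives a current in $c_1(S)$, so Corollary \ref{cor:main} fails. The intermediate case, in which the closure of the group generated by $N$ is one-dimensional, is less obvious.

\begin{proposition}\label{prop:sharp}
There is a nine-point pair whose normal bundle is non-torsion and Diophantine, but for which no neighbourhood of $Y$ biholomorphic to a flat disc bundle in $N$ has full measure.
\end{proposition}

\begin{proof}
Assume the contrary. Steps 1--3 of \S\ref{section:K3} used (A) only to obtain such neighbourhoods. They then apply whenever the periods on $\Lambda$ span $\cx$ over $\rl$ and satisfy $|\per(v)|\geq c|v|^{-1}$ for $v\neq0$.

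Let $u_k,u_k'$ $(k=1,2,3)$ be the standard bases of the three hyperbolic planes in the K3 lattice. Put
\[
\Lambda:=\langle u_1,u_2,u_3\rangle,\qquad\Lambda':=\langle u_1,u_2,u_3'\rangle,\qquad u:=u_1-\sqrt2\,u_2.
\]
The real vector $u$ is isotropic and is not proportional to a rational vector. Hence a very general period point orthogonal to $u$ defines a K3 surface $X$ with Picard number zero. The ratio $\per(u_3)/\per(u_2)$ is not real, since otherwise $H^{1,1}(X,\rl)$ would contain an isotropic plane. The same holds for $u_3'$. As $\sqrt2$ is badly approximable, both $\Lambda$ and $\Lambda'$ satisfy the conditions above.

We obtain two slabs $V,V'\subset X$ of full measure, with linear functions $t$ and $t'$. Since $X$ contains no curves, the Hodge isometries of Step 3 are induced by isomorphisms up to sign. So the images of $H_2(V,\itg)$ and $H_2(V',\itg)$ in $H_2(X,\itg)$ are $\Lambda$ and $\Lambda'$.

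Take a point $x\in V\cap V'$, and non-negative cut-off functions $\eta$ and $\eta'$ which are positive at $t(x)$ and $t'(x)$. The closed semi-positive forms
\[
\omega:=\eta(t)\,\ai\,\del t\wedge\delbar t,\qquad\omega':=\eta'(t')\,\ai\,\del t'\wedge\delbar t'
\]
have compact support in $V$ and $V'$. Their classes lie in $\Lambda\otimes\rl$ and $\Lambda'\otimes\rl$, and are of type $(1,1)$. So both are multiples of $u$. Hence $\int_X\omega\wedge\omega'=0$, and $\omega\wedge\omega'$ vanishes identically. As $x$ was arbitrary, the Levi foliations of $V$ and $V'$ agree on $V\cap V'$.

The leaf of $V$ through $x$ therefore stays in the compact set $\{t'=t'(x)\}$. It is dense in $\{t=t(x)\}$, so these two tori coincide. This gives $\Lambda=\Lambda'$, a contradiction.
\end{proof}

Proposition \ref{prop:sharp} leaves open the possibility that $h$ continues with critical points in this case. Our method does not decide this, and it gives no information on $K$ finer than its measure.

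\begin{question}
Let $N$ be non-torsion but not satisfy (A). Is $[Y]$ still unitary flat on an open neighbourhood of $Y$ of full measure?
\end{question}

\begin{question}
Assume (A). Is the Hausdorff dimension of $K$ less than four, and how does it depend on $N$?
\end{question}

\end{document}
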